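\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{palatino}
\usepackage{tikz-cd}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Surface groups of mapping classes are realized by diffeomorphisms of simply connected $4$-manifolds}
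\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed, simply connected, smooth $4$-manifold and let $\Sigma_g$ be a closed, oriented surface of genus $g\geq 2$. We solve the Nielsen realization problem for surface groups acting on $M$: every homomorphism from $\pi_1(\Sigma_g)$ to the smooth mapping class group of $M$ lifts to $\Diff^+(M)$. More strongly, every oriented smooth $M$-bundle over $\Sigma_g$ is flat. There is no hypothesis on the monodromy, and the base is neither stabilized nor replaced by a finite cover. If $M$ is a rational manifold $\CP^2\#N\overline{\CP^2}$ with $N \geq 3$ or a K3 manifold, it follows that a surface subgroup of the topological mapping class group lifts to $\Diff^+(M)$ as soon as each of its elements is represented by a diffeomorphism.
\end{abstract}

\section{Introduction}\label{sec:introduction}

A closed, oriented, smooth manifold $M$ has a smooth and a topological \emph{mapping class group},
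\[
\MCG(M):=\pi_0(\Diff^+(M)),\qquad \Mod(M):=\pi_0(\Homeo^+(M)).
\]
The \emph{Nielsen realization problem} asks which groups of mapping classes come from actions on $M$ by diffeomorphisms. Throughout, diffeomorphisms are of class $C^\infty$.

Suppose that $M$ is a simply connected $4$-manifold. The infinite groups that are known to be realized typically come with some extra structure on $M$. For the rational manifolds
\[
M_N:=\CP^2\#N\overline{\CP^2},
\]
Lee \cite{lee} used conic bundles to realize a free abelian subgroup of finite index in the stabilizer of a primitive isotropic class of minimal genus $0$. Farb--Looijenga \cite{FL-MW} realized groups of a similar kind using elliptic fibrations. A general group of mapping classes has no such structure to work with.

Free groups can always be realized, so a basic test case is the one-relator group
\[
\pi_1(\Sigma_g)=\langle a_1,b_1,\dots,a_g,b_g \mid [a_1,b_1]\cdots[a_g,b_g]\rangle ,
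\]
where $[a,b]:=aba^{-1}b^{-1}$. When $M$ is itself a surface, this case is the well-known question of whether every surface bundle over a surface is flat (see \cite{KM, BCS, MT}). In this paper we settle it for all simply connected $4$-manifolds and all $g \geq 2$.

\bigskip
\noindent
{\bf Realizing surface groups by diffeomorphisms.} Our first theorem says that there is never an obstruction.

\begin{thm}[{\bf Nielsen realization for surface groups}]\label{thm:nielsen}
Let $M$ be a closed, simply connected, smooth $4$-manifold and let $g\geq 2$. For every homomorphism $\rho:\pi_1(\Sigma_g)\to\MCG(M)$ there is a homomorphism $\tilde\rho$ completing the commutative diagram
\begin{center}
\begin{tikzcd}
& \Diff^+(M) \arrow[d] \\
\pi_1(\Sigma_g) \arrow[ru, "\tilde\rho", dashed] \arrow[r, "\rho"] & \MCG(M).
\end{tikzcd}
\end{center}
\end{thm}

For rational and K3 manifolds this has a purely homological form. By Freedman \cite{freedman} and Quinn \cite{quinn}, $\Mod(M)$ is the isometry group of the intersection form on $H_2(M;\Z)$. Let $\Gamma(M)\leq \Mod(M)$ be the image of $\Diff^+(M)$. By Wall \cite{wall}, $\Gamma(M_N)=\Mod(M_N)\cong \OO(1,N)(\Z)$ for $N\leq 9$. For all $N\geq 3$, the group $\Gamma(M_N)$ contains $\OO(1,3)(\Z)$ and hence contains many surface groups.

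\begin{cor}\label{cor:rational}
Let $M$ be a K3 manifold or $M_N$ with $N\geq 3$, and let $g\geq 2$. Every homomorphism $\pi_1(\Sigma_g)\to\Gamma(M)$ lifts to $\Diff^+(M)$.
\end{cor}

A smooth $M$-bundle over $\Sigma_g$ is \emph{flat} if it is isomorphic to the suspension of a homomorphism $\pi_1(\Sigma_g)\to\Diff^+(M)$. Since $\pi_1(\Diff^+(M))$ is often nontrivial, a bundle is not determined by its monodromy. Theorem \ref{thm:nielsen} says that some bundle with monodromy $\rho$ is flat. In fact they all are.

\begin{thm}[{\bf Flatness of bundles over surfaces}]\label{thm:flat}
Let $M$ be a closed, simply connected, smooth $4$-manifold and let $g\geq 2$. Every $M$-bundle over $\Sigma_g$ with structure group $\Diff^+(M)$ is flat.
\end{thm}

So these bundles satisfy no analogue of the Milnor--Wood inequality \cite{milnor, wood}, and no invariant of families, such as a families Seiberg--Witten invariant, can obstruct their flatness. Theorem \ref{thm:flat} is false for $g=0$, because there are nontrivial $\CP^2$-bundles over the sphere. We do not know whether either theorem holds for $g=1$.

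Both theorems follow from a path-lifting property of the product of two commutators.

\begin{thm}[{\bf Lifting isotopies}]\label{thm:lifting}
Let $M$ be a closed, simply connected, smooth $4$-manifold. Let $\alpha,\beta,\gamma,\delta\in\Diff^+(M)$ and let $(z_t)_{t\in[0,1]}$ be an isotopy with $z_0=[\alpha,\beta][\gamma,\delta]$. There are isotopies $a_t,b_t,c_t,d_t$ starting at $\alpha,\beta,\gamma,\delta$ respectively such that
\[
[a_1,b_1][c_1,d_1]=z_1
\]
and the paths $[a_t,b_t][c_t,d_t]$ and $z_t$ are homotopic relative to their endpoints.
\end{thm}

The proof is dynamical. We first show that every isotopy class contains a diffeomorphism with a sink that attracts everything outside a compact set $R$ of box dimension just above $2$. We use such a diffeomorphism in the first commutator. By general position, the second commutator can be made to satisfy the required equation near $R$. The remaining error is then supported in the basin of the sink, so conjugation moves it into an arbitrarily small ball. There it is cancelled by a local change of the second commutator.

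\bigskip
\noindent
{\bf Related work.} Most work on Nielsen realization in dimension $4$ concerns finite groups, for which realization often fails; see for example \cite{FL-K3, BK, lee-dp, AB, baraglia, pesikoff}. Among infinite groups, the positive results \cite{lee, FL-MW} were the starting point of this paper. In the negative direction, Giansiracusa--Kupers--Tshishiku \cite{GKT} showed that the mapping class group of a K3 manifold is not realized, in analogy with the theorem of Morita \cite{morita} for surfaces.

The closest predecessor of Theorem \ref{thm:flat} is the theorem of Kotschick--Morita \cite{KM} that a surface bundle over a surface becomes flat after enough handles with trivial monodromy are added to the base. Their argument rests on Thurston's perfectness theorem \cite{thurston} and works for any fiber. It changes the group being realized, so it does not apply to a given surface subgroup. See Nariman \cite{nariman} for flatness up to cobordism, and Bestvina--Church--Souto \cite{BCS} for surface groups of mapping classes of a punctured surface that are not realized.

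The case $\alpha=\beta=\gamma=\delta=\Id$ of Theorem \ref{thm:lifting} bounds commutator length in the identity component $\Diff_0(M)$. Such bounds were proved by Burago--Ivanov--Polterovich \cite{BIP} and Tsuboi \cite{tsuboi1, tsuboi2} in dimensions other than $2$ and $4$, and for $4$-manifolds without $2$-handles. They fail for surfaces of positive genus by Bowden--Hensel--Webb \cite{BHW}. A bound on commutator length does not by itself give Theorem \ref{thm:nielsen}, where the isotopy class of every generator is prescribed. We do use the displacement method of \cite{BIP}, in Lemma \ref{lem:ball}. Our repeller $R$ is in the spirit of the handle-preserving diffeomorphisms of Smale and Shub--Sullivan \cite{SS}, and we estimate its dimension by a covering argument like that of Douady--Oesterl\'e \cite{DO}.

\bigskip
\noindent
{\bf Organization of the paper.} Section \ref{sec:prelim} sets up notation for isotopies and proves the general position results that we need. Section \ref{sec:lifting} proves Theorem \ref{thm:lifting}. Section \ref{sec:consequences} deduces Theorems \ref{thm:nielsen} and \ref{thm:flat} and Corollary \ref{cor:rational}.

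\section{Isotopies and general position}\label{sec:prelim}

In this section $M$ is any closed, connected, oriented, smooth $4$-manifold, with a fixed Riemannian metric. All balls in $M$ are smoothly embedded. We use the disk theorem \cite{palais} freely: in a connected, oriented $4$-manifold, any two orientation-preserving embeddings of a finite disjoint union of closed $4$-balls differ by a compactly supported ambient isotopy.

\subsection{Groups of isotopies}

Let $\cE$ be the group of paths in $\Diff^+(M)$ up to homotopy relative to endpoints, under pointwise composition. We regard diffeomorphisms as constant paths. An element of $\cE$ acts on $M$ by its terminal point; this is the meaning of $fC$ for $f\in\cE$ and $C\subseteq M$.

Let $\cG\leq\cE$ be the normal subgroup of paths starting at $\Id$. It is the universal cover of $\Diff_0(M)$, a connected topological group. Two elements of $\cE$ start at the same diffeomorphism exactly when they lie in the same coset of $\cG$.

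An element of $\cG$ is \emph{supported in} a set $O \subseteq M$ if it is represented by an isotopy that is the identity outside a compact subset of $O$. For a closed set $C\subseteq M$, let
\[
G(C):=\{y\in\cG : y\text{ is supported in }M-C\}.
\]
This is a subgroup, and $fG(C)f^{-1}=G(fC)$ for all $f\in\cE$. The next lemma is the usual fragmentation lemma.

\begin{lem}\label{lem:fragment}
If $C_1,\dots,C_k\subseteq M$ are closed and $C_1\cap\dots\cap C_k=\emptyset$, then $G(C_1)\cdots G(C_k)$ is a neighborhood of $1$ in $\cG$.
\end{lem}
\begin{proof}
Take a partition of unity $\chi_1,\dots,\chi_k$ with $\supp(\chi_i)\cap C_i=\emptyset$. An element near $1$ has the form $f(p)=\exp_p(\xi(p))$ for a small vector field $\xi$. Let $f_i$ be the element obtained in the same way from $(\chi_1+\dots+\chi_i)\xi$, with $f_0=1$. Then $f=(f_0^{-1}f_1)\cdots(f_{k-1}^{-1}f_k)$. Scaling $\xi$ to $0$ shows that $f_{i-1}^{-1}f_i\in G(C_i)$.
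\end{proof}

A \emph{shear} is a diffeomorphism of $M$ that is compactly supported in a chart $\R^3\times\R\hookrightarrow M$ and preserves each vertical line $\{u\}\times\R$. Linear interpolation in the chart makes it an element of $\cG$.

\begin{lem}\label{lem:shears}
The shears generate $\cG$.
\end{lem}
\begin{proof}
Since $\cG$ is connected, Lemma \ref{lem:fragment} and its proof reduce us to a $C^1$-small diffeomorphism $f=(f_1,\dots,f_4)$ with compact support in a chart $\R^4$. Let $h_k(t):=(f_1(t),\dots,f_k(t),t_{k+1},\dots,t_4)$. Each $h_k$ is a $C^1$-small diffeomorphism with compact support, $h_0=\Id$ and $h_4=f$. The map $h_kh_{k-1}^{-1}$ changes only the $k$-th coordinate, so it is a shear.
\end{proof}

\subsection{Commutators supported in balls}

Let $H$ be the group of compactly supported isotopies of $\R^4$ starting at the identity, up to compactly supported homotopy relative to endpoints. We quote two results.
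\begin{enumerate}[(a)]
\item The group $H$ is perfect (Thurston \cite{thurston}; see \cite[Chapter 2]{banyaga}).
\item Let $L_0\leq L$ be groups and let $F\in L$. If the subgroups $F^kL_0F^{-k}$, $k\geq 0$, commute pairwise, then each element of $[L_0,L_0]$ is a product of two commutators in $L$ (Burago--Ivanov--Polterovich \cite[Corollary 2.3]{BIP}).
\end{enumerate}

\begin{lem}[\cite{BIP}]\label{lem:ball}
Every element of $H$ is a product of two commutators.
\end{lem}
\begin{proof}
The element lies in the subgroup $L_0$ of isotopies supported in some bounded open round ball $B$, and $L_0$ is perfect by (a). Apply (b) to an element $F\in H$ for which the balls $F^k(B)$ are pairwise disjoint.
\end{proof}

With three copies of $H$ available, two commutators can be traded for one.

\begin{lem}\label{lem:wreath}
In the wreath product $H^3\rtimes S_3$, let $\sigma=(1\,2)$ and $\tau=(1\,3)$. For every $h\in H^3$ there are $f,f'\in H^3$ with $[f\sigma,f'\tau]=[\sigma,\tau]h$.
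\end{lem}
\begin{proof}
Identify $H^3\rtimes S_3$ with the group of bijections of $H\times\{1,2,3\}$ that commute with right multiplication by $H$. Given $p,q,r,s\in H$, define $C\in H^3\sigma$ and $D\in H^3\tau$ by the first two rows below. The third row is computed from them.
\[
\begin{array}{rlll}
C: & (k,1)\mapsto (k,2), & (k,2)\mapsto(pk,1), & (k,3)\mapsto (qk,3),\\
D: & (k,1)\mapsto (k,3), & (k,2)\mapsto(sk,2), & (k,3)\mapsto (rk,1),\\
{[C,D]}: & (k,1)\mapsto (rq^{-1}r^{-1}k,2), & (k,2)\mapsto(qs^{-1}k,3), & (k,3)\mapsto (psp^{-1}k,1).
\end{array}
\]
So $[C,D]^3$ acts on $H\times\{1\}$ as left multiplication by
\[
psp^{-1}\cdot qs^{-1}\cdot rq^{-1}r^{-1}=[p,s]\,[sqs^{-1},rs^{-1}].
\]
By Lemma \ref{lem:ball} this can be any element of $H$. Choose $p,q,r,s$ so that the cubes of $A:=[C,D]$ and $A':=[\sigma,\tau]h$ agree on $H\times\{1\}$. Both $A$ and $A'$ induce the same $3$-cycle. Let $K\in H^3$ be equal to $(A')^iA^{-i}$ on $A^i(H\times\{1\})$ for $i=0,1,2$. Then $A'=KAK^{-1}=[KCK^{-1},KDK^{-1}]$.
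\end{proof}

\subsection{General position for compact sets}

For a compact subset $X$ of a manifold, let $n(X,r)$ be the least number of balls of radius $r$ that cover $X$. In this paper $\dim X$ always denotes the \emph{upper box dimension}
\[
\dim X:=\limsup_{r\to 0}\frac{\log n(X,r)}{\log(1/r)},\qquad \dim\emptyset:=-\infty .
\]
It does not increase under Lipschitz maps, it is subadditive under products, and the dimension of a finite union is the largest dimension of its members \cite{falconer}. The following is a standard kind of counting argument (cf.\ \cite[Chapter 8]{falconer}). Diffeomorphisms act diagonally on $M^m$.

\begin{lem}\label{lem:gp}
Let $O\subseteq M$ be open, and let $X\subseteq O^m$ be a compact set of $m$-tuples of pairwise distinct points. Let $Y_1,\dots,Y_l\subseteq M^m$ be compact. There are elements $\theta\in\cG$, supported in $O$ and arbitrarily close to $1$, such that for all $i$,
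\[
\dim(\theta X\cap Y_i)\leq\dim X+\dim Y_i-4m .
\]
In particular, $\theta X\cap Y_i=\emptyset$ if the right-hand side is negative.
\end{lem}
\begin{proof}
Choose vector fields $\xi_1,\dots,\xi_k$ with compact support in $O$ whose diagonal actions span the tangent space of $M^m$ at every point of $X$. For $\lambda\in\R^k$ let $\theta_\lambda$ be the time-$1$ flow of $\sum\lambda_j\xi_j$. On a small closed cube $\Lambda$ about $0$, the maps $\lambda\mapsto\theta_\lambda(p)$ with $p\in X$ form a compact family of submersions. Hence there is a constant $A$ such that for all $p\in X$, $q\in M^m$ and $r>0$, the set of $\lambda\in\Lambda$ with $\operatorname{dist}(\theta_\lambda(p),q)\leq r$ has measure at most $Ar^{4m}$. Let $L$ be a common Lipschitz constant for the maps $\theta_\lambda$ on $M^m$.

It suffices to show that the inequality for $Y=Y_i$ holds for almost every $\lambda\in\Lambda$. Fix $s>\dim X$ and $t>\dim Y$, and put $e:=s+t-4m$. For each $n$ choose $2^{-n}$-dense subsets of $X$ and $Y$ with $O(2^{ns})$ and $O(2^{nt})$ points. Let $\nu_n(\lambda)$ be the number of pairs $(p,q)$ of these points with $\operatorname{dist}(\theta_\lambda(p),q)\leq(L+1)2^{-n}$. Then $\theta_\lambda X\cap Y$ is covered by $\nu_n(\lambda)$ balls of radius $2^{-n}$, and $\int_\Lambda\nu_n=O(2^{ne})$. So $\sum_n n^{-2}2^{-ne}\nu_n(\lambda)$ is finite for almost every $\lambda$. For such $\lambda$ we get $\dim(\theta_\lambda X\cap Y)\leq e$; if $e<0$, the integer $\nu_n(\lambda)$ is eventually $0$. Now let $s$ and $t$ decrease to $\dim X$ and $\dim Y$ along sequences.
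\end{proof}

\begin{defn}\label{defn:thin}
Fix $\eta:=1/5$. A compact set $C\subseteq M$ is \emph{thin} if $\dim C\leq 2+\eta$. Two thin sets $C,C'$ are \emph{transverse} if $\dim(C\cap C')\leq 2\eta$. A sequence $(C_1,C_2,C_3,C_4)$ of thin sets is a \emph{chain} if consecutive terms are transverse and
\[
C_1\cap C_2\cap C_3=C_2\cap C_3\cap C_4=\emptyset .
\]
\end{defn}

Thin sets behave like surfaces. By Lemma \ref{lem:gp} with $m=1$, a small isotopy makes a thin set transverse to finitely many given thin sets and disjoint from a given compact set of dimension at most $2\eta$. The complement of a thin set is dense, and it is connected because an arc with endpoints in the complement can be moved off the set relative to its ends.

\subsection{Products of the groups $G(C)$}

\begin{prop}\label{prop:dense}
If $(C_1,\dots,C_4)$ is a chain, then $\Pi:=G(C_1)G(C_2)G(C_3)G(C_4)$ is dense in $\cG$.
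\end{prop}
\begin{proof}
To an element $\pi=y_1y_2y_3y_4$ with $y_i\in G(C_i)$ we associate the sets
\[
(D_1,D_2,D_3,D_4):=(C_1,\ y_1C_2,\ y_1y_2C_3,\ y_1y_2y_3C_4).
\]
Since $y_i$ fixes $C_i$ pointwise, each intersection of two or three consecutive $D_i$ is the image under a diffeomorphism of the corresponding intersection of the $C_i$. So $(D_1,\dots,D_4)$ is a chain. Moreover,
\begin{equation}\label{eqn:rebase}
G(D_1)G(D_2)G(D_3)G(D_4)\,\pi=G(C_1)y_1\,G(C_2)y_2\,G(C_3)y_3\,G(C_4)y_4=\Pi .
\end{equation}
It is enough to prove that, for every chain, the closure $\overline\Pi$ contains every shear $F$. Indeed, applying this to the chain $(D_i)$ and using (\ref{eqn:rebase}) gives $F\pi\in\overline\Pi$ for all $\pi\in\Pi$. Thus $F\overline\Pi\subseteq\overline\Pi$ for all shears $F$, and $\overline\Pi=\cG$ by Lemma \ref{lem:shears}. So fix a shear $F$, supported in a closed cube $Q$ of a chart $\R^3\times\R$.

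\smallskip
\emph{There are elements $\pi\in\Pi$ arbitrarily close to $1$ for which the $D_i$ are pairwise transverse and no three of them meet.} The set $C_1\cap C_3$ misses $C_2$, so it has a compact neighborhood $X$ in $C_1$ that misses $C_2$. For $\theta$ near $1$ we have $\theta C_1\cap C_3=\theta X\cap C_3$. By Lemma \ref{lem:gp} there is a small $\theta\in G(C_2)$ such that $\theta C_1$ is transverse to $C_3$ and misses $C_3\cap C_4$.

Now $C_4\cap(\theta C_1\cup C_2)$ misses $C_3$, and $\theta C_1\cap C_2=C_1\cap C_2$. In the same way, there is a small $\theta'\in G(C_3)$ such that $\theta'C_4$ is transverse to $\theta C_1$ and to $C_2$ and misses $\theta C_1\cap C_2$. The sets $\theta C_1,C_2,C_3,\theta'C_4$ are then pairwise transverse with no triple points. Their images under $\theta^{-1}$ are the sets $D_i$ associated to $\pi=1\cdot\theta^{-1}\cdot\theta'\cdot 1$.

\smallskip
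\emph{For such sets $D_i$, there are elements $\psi\in\cG$ arbitrarily close to $1$ such that no vertical segment of $Q$ meets all four sets $\psi D_i$.} Let $Y_m\subseteq M^m$ be the set of $m$-tuples of points lying on a common vertical segment of $Q$. It is compact and $\dim Y_m= m+3$. For a partition $P=\{P_1,\dots,P_m\}$ of $\{1,2,3,4\}$ into blocks of size at most $2$, let
\[
X_P:=\prod_{k=1}^m\ \bigcap_{i\in P_k}D_i\ \subseteq M^m .
\]
There are $4-m$ blocks of size $2$ and $2m-4$ blocks of size $1$, so $\dim X_P\leq 4m-8+4\eta$. Therefore
\[
\dim X_P+\dim Y_m-4m\leq m-5+4\eta<0 .
\]
We arrange that $\psi X_P\cap Y_m=\emptyset$ by successive small perturbations of $\psi$, treating the partitions in order of increasing $m$. These conditions are open, so earlier ones persist. Since the $D_i$ have no triple points, a tuple in $\psi X_P$ with a repeated point gives a tuple for a coarser partition of the same kind, so it is already outside $Y_m$. Remove from $\psi X_P$ a relatively open neighborhood of such tuples whose closure misses $Y_m$, and apply Lemma \ref{lem:gp} to the compact set that remains. The case $m=4$ is the claim.

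\smallskip
\emph{Conclusion.} The projections of the compact sets $\psi D_i\cap Q$ to $\R^3$ have no common point. Choose a partition of unity $\chi_1,\dots,\chi_4$ on $\R^3$ such that $\supp(\chi_i)$ misses the $i$-th projection. Write $F(u,t)=(u,f(u,t))$, put $s_i:=\chi_1+\dots+\chi_i$, and define shears
\[
F_i(u,t):=\big(u,\ (1-s_i(u))\,t+s_i(u)f(u,t)\big),\qquad 0\leq i\leq 4 .
\]
Then $F_0=\Id$ and $F_4=F$. The shear $F_{i-1}^{-1}F_i$ is supported in $Q\cap(\supp(\chi_i)\times\R)$, so it lies in $G(\psi D_i)$. The shears of one chart form a convex set, so $F=(F_0^{-1}F_1)\cdots(F_3^{-1}F_4)$ holds in $\cG$. By (\ref{eqn:rebase}), $\psi^{-1}F\psi\,\pi\in\Pi$. Since $\pi$ and $\psi$ can be taken arbitrarily close to $1$, we have $F\in\overline\Pi$.
\end{proof}

A fifth factor turns density into an exact statement.

\begin{cor}\label{cor:five}
Let $(C_1,\dots,C_4)$ be a chain, let $C_0\subseteq M$ be closed, and let $f\in\cG$ satisfy $C_0\cap C_1\cap fC_4=\emptyset$. Then
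\[
f\in G(C_0)G(C_1)G(C_2)G(C_3)G(C_4).
\]
\end{cor}
\begin{proof}
By Lemma \ref{lem:fragment}, the set $G(C_1)G(C_0)fG(C_4)=G(C_1)G(C_0)G(fC_4)f$ is a neighborhood of $f$. By Proposition \ref{prop:dense} it meets $G(C_1)G(C_2)G(C_3)G(C_4)$.
\end{proof}

\section{Theorem \ref{thm:lifting}: Lifting isotopies}\label{sec:lifting}

From now on $M$ is simply connected. In the notation of Section \ref{sec:prelim}, we are given $z\in\cG[\alpha,\beta][\gamma,\delta]$, and we must find $a\in\cG\alpha$, $b\in\cG\beta$, $c\in\cG\gamma$ and $d\in\cG\delta$ with
\[
[a,b][c,d]=z\quad\text{in }\cE .
\]
The argument has four steps.
\begin{enumerate}[(1)]
\item Find, in any isotopy class, a diffeomorphism with a sink whose basin has thin complement $R$.
\item Show that a commutator $[c,d]$ can be prescribed modulo $G(R)$.
\item Modify $c$ and $d$ so that their commutator can also absorb every isotopy supported in a small ball.
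\item Use the sink to move the remaining error into that ball.
\end{enumerate}
Simple connectivity is used only in Step 1.

\subsection{Step 1: Diffeomorphisms with a thin repeller}

\begin{lem}\label{lem:collapse}
There are a closed ball $D\subseteq M$ and a smooth family of maps $\phi_s:M\to M$, $s\in[0,1]$, such that $\phi_1=\Id$, the map $\phi_s$ is a diffeomorphism for $s>0$, and the derivative of $\phi_0$ has rank at most $2$ at every point of $M-\Int D$.
\end{lem}
\begin{proof}
Take a handle decomposition of $M$ with one $0$-handle and one $4$-handle, in which handles are attached in order of index. Let $U$ be the union of the $0$- and $1$-handles, let $P$ be the union of the core disks of the $2$-handles, and let $V$ be the union of the $3$- and $4$-handles.

The complement of the $0$-handle is simply connected, and homotopic arcs in a $4$-manifold are isotopic. So the cores of the $1$-handles can be isotoped into a ball slightly larger than the $0$-handle. After thinning the $1$-handles and reversing the isotopy, we see that $U$ lies in the interior of a closed ball $D_1$. Dually, $V$ lies in the interior of a ball. The union of the handles of index at most $2$ can be isotoped into any neighborhood of $U\cup P$. Hence every compact subset of $M-(U\cup P)$ lies in an isotopic copy of $V$, and so in the interior of a ball.

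Choose disjoint charts $\R^2\times\R^2$ about the disks of $P$, with each disk contained in $\R^2\times\{0\}$. In each chart put
\[
\phi_s''(u,v):=\big(u,\ (1-(1-s)\chi_1(u)\chi_2(|v|))\,v\big).
\]
Here $\chi_1$ and $\chi_2$ have compact support and values in $[0,1]$, $\chi_1=1$ near the disk, and $\chi_2$ is nonincreasing and equal to $1$ near $0$. Extend $\phi_s''$ by the identity. It is a diffeomorphism for $s>0$, and $\phi_0''$ has rank $2$ near $P$. Take the support of $\chi_2$ so small that $\phi_0''(U)\subseteq\Int D_1$.

Radial scaling in a chart about $D_1$ similarly gives a family $\phi_s'$, consisting of diffeomorphisms for $s>0$, such that $\phi_1'=\Id$ and $\phi_0'$ is constant on $D_1$. Let $\phi_s:=\phi_s'\circ\phi_s''$. Then $\phi_0$ has rank at most $2$ on an open neighborhood of $U\cup P$. The complement of this neighborhood lies in the interior of a ball $D$.
\end{proof}

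\begin{prop}\label{prop:repeller}
Every isotopy class in $\Diff^+(M)$ contains a diffeomorphism $x$ with a thin set $R=x(R)$ and a fixed point $o\notin R$ such that, as $n\to+\infty$, the maps $x^n$ converge to $o$ uniformly on compact subsets of $M-R$.
\end{prop}
\begin{proof}
Take $D$ and $\phi_s$ from Lemma \ref{lem:collapse}, and let $K:=M-\Int D$. The compact set $\phi_0(K)$ has measure zero, so it misses some closed ball. By the disk theorem, the inverse of the given isotopy class contains a diffeomorphism $h$ that takes this ball onto $D$. Let $h_s:=h\circ\phi_s$. Then $h_s(K)\subseteq M-D$ for $s=0$, and hence for all small $s$. For small $s>0$ define
\[
R_s:=\bigcap_{n\geq 0}h_s^n(K).
\]
This is a compact set with $h_s(R_s)=R_s$.

We claim that $R_s$ is thin when $s$ is small. Let $L\geq 1$ bound the derivatives of all the maps $h_s$, and let $0<\lambda<1$. Since $h_0$ has rank at most $2$ on $K$, we can choose $s>0$ so that the two smallest singular values of the derivative of $h_s$ are at most $\lambda/10$ on $K$. By Taylor's theorem there is $r_0>0$ with the following property. For $p\in K$ and $r\leq r_0$, the set $h_s(B(p,r))$ lies within distance $\lambda r/5$ of a flat $2$-disk of radius $Lr$, in normal coordinates at $h_s(p)$. Hence $h_s(B(p,r)\cap K)$ is covered by at most $A\lambda^{-2}$ balls of radius $\lambda r$ centered in $K$, where $A$ depends only on $L$. By induction, $h_s^n(K)$ is covered by $O((A\lambda^{-2})^n)$ balls of radius $\lambda^nr_0$. Therefore
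\[
\dim R_s\leq 2+\frac{\log A}{\log(1/\lambda)} ,
\]
which is at most $2+\eta$ for small $\lambda$. Fix such a $\lambda$ and $s$, and put $R:=R_s$ and $x_1:=h_s^{-1}$.

We have $x_1(D)\subseteq\Int D$, and $R$ is the set of points whose forward $x_1$-orbit never enters $\Int D$. Identify $D$ with the closed unit ball, and choose a concentric closed ball $D'$ with $x_1(D)\subseteq D'\subseteq\Int D$. Let $\kappa$ be a radial diffeomorphism, supported in $\Int D$, that is multiplication by $\varepsilon$ on $D'$. Put $x:=x_1\circ\kappa$. Then $x=x_1$ on $K$ and $x(D)\subseteq D'$. For small $\varepsilon$ the map $x:D'\to D'$ is a strict contraction, so $x^n$ converges uniformly on $D$ to a fixed point $o$. Finally, $M-R$ is the increasing union of the open sets $x^{-n}(\Int D)$.
\end{proof}

\subsection{Step 2: Prescribing a commutator modulo $G(R)$}

\begin{prop}\label{prop:prescribe}
Let $R$ be thin, let $c,d\in\cE$, and let $j\in\cG[c,d]$. Suppose that
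\begin{enumerate}[(a)]
\item $R$ is transverse to $cR$ and to $dR$,
\item $R\cap cR\cap d^{-1}R=R\cap c^{-1}R\cap d^{-1}R=\emptyset$, and
\item $R\cap cR\cap jR=\emptyset$.
\end{enumerate}
Then there are $c'\in\cG c$ and $d'\in\cG d$ with $[c',d']\in G(R)\,j$.
\end{prop}
\begin{proof}
Let
\[
(C_0,C_1,C_2,C_3,C_4):=(R,\ cR,\ cdR,\ cdc^{-1}R,\ [c,d]R).
\]
Consecutive terms are transverse by (a). Since
\[
C_1\cap C_2\cap C_3=cd\,(d^{-1}R\cap R\cap c^{-1}R),\qquad C_2\cap C_3\cap C_4=cdc^{-1}(cR\cap R\cap d^{-1}R),
\]
condition (b) shows that $(C_1,\dots,C_4)$ is a chain. By (c), Corollary \ref{cor:five} applies to $f:=j[c,d]^{-1}$. Writing each $G(C_i)$ as a conjugate of $G(R)$, we obtain
\[
j=y_0\,c\,y_1\,d\,y_2\,c^{-1}y_3\,d^{-1}y_4\qquad\text{with }y_0,\dots,y_4\in G(R).
\]
For any $f_1,\dots,f_4\in\cG$,
\begin{equation}\label{eqn:commutator}
[f_1cf_2,\ f_3df_4]=f_1\,c\,(f_2f_3)\,d\,(f_4f_2^{-1})\,c^{-1}(f_1^{-1}f_4^{-1})\,d^{-1}f_3^{-1}.
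\end{equation}
Take $f_3=y_4^{-1}$, $f_2=y_1y_4$, $f_4=y_2y_1y_4$ and $f_1=(y_3y_2y_1y_4)^{-1}$. The right-hand side becomes $f_1y_0^{-1}j$, which lies in $G(R)\,j$.
\end{proof}

\subsection{Step 3: Absorbing isotopies supported in a small ball}

\begin{prop}\label{prop:absorb}
Let $R$ be thin, and let $c,d,j\in\cE$ satisfy $[c,d]\in G(R)\,j$. Let $o_1\in M-(R\cup j^{-1}R)$. There are $c'\in\cG c$, $d'\in\cG d$ and an open ball $T$ containing $o_1$ such that
\begin{enumerate}[(a)]
\item $[c',d']\in G(R)\,j$, and
\item for every $u\in\cG$ supported in $T$, there are $c''\in\cG c$ and $d''\in\cG d$ with $[c'',d'']=[c',d']\,u$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the thin set
\[
S:=R\ \cup\ c^{-1}R\ \cup\ (cd)^{-1}R\ \cup\ (cdc^{-1})^{-1}R\ \cup\ [c,d]^{-1}R .
\]
Conjugating both $c$ and $d$ by an element $\theta\in G(R\cup j^{-1}R)$ preserves the condition $[c,d]\in G(R)\,j$ and replaces $S$ by $\theta S$. Since $S$ is nowhere dense, we may therefore assume that $o_1\notin S$.

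Let $c'=f_1cf_2$ and $d'=f_3df_4$ with $f_1,\dots,f_4\in G(S)$. Each of the five elements of $G(S)$ inserted on the right-hand side of (\ref{eqn:commutator}) becomes an element of $G(R)$ when it is moved to the far left. So (a) holds for every such choice.

Choose $o_2,o_3\in M-S$ so that $o_1,o_2,o_3$ are distinct. Choose $f_2,f_4\in G(S)$ so that the points $cf_2(o_i)$ and $df_4(o_i)$ lie outside $S$. Let $\iota_1,\iota_2,\iota_3$ be orientation-preserving embeddings of the closed unit ball, with disjoint images centered at $o_1,o_2,o_3$. Take them so small that these images, and their translates by $cf_2$ and by $df_4$, miss $S$. Since $M-S$ is connected, the disk theorem gives $f_1,f_3\in G(S)$ such that
\[
c'\circ\iota_i=\iota_{\sigma(i)},\qquad d'\circ\iota_i=\iota_{\tau(i)}\qquad (i=1,2,3),
\]
where $\sigma=(1\,2)$ and $\tau=(1\,3)$. Let $T$ be the interior of the image of $\iota_1$.

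Identify the open unit ball with $\R^4$. The embeddings $\iota_i$ define a homomorphism $H^3\to\cG$ whose image contains every element supported in $T$. Let $\mathbb F$ be the free group on symbols $\bar c,\bar d$, acting on $H^3$ by the permutations $\sigma,\tau$. The displayed equations show that our homomorphism extends to $H^3\rtimes\mathbb F\to\cE$, with $\bar c\mapsto c'$ and $\bar d\mapsto d'$. The quotient map $H^3\rtimes\mathbb F\to H^3\rtimes S_3$ is injective on each coset of $H^3$. So by Lemma \ref{lem:wreath}, for each $h\in H^3$ there are $f,f'\in H^3$ with $[f\bar c,f'\bar d]=[\bar c,\bar d]h$. Mapping this equation to $\cE$ proves (b).
\end{proof}

\subsection{Step 4: Moving the error into the sink}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
Choose $x\in\cG\,\beta\alpha\beta^{-1}$ whose terminal point is a diffeomorphism as in Proposition \ref{prop:repeller}, with thin set $R$ and sink $o$. All fixed points of $x$ lie in $R\cup\{o\}$. For $b\in\cG\beta$, to be chosen below, put
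\[
a:=b^{-1}xb\in\cG\alpha,\qquad j:=[a,b]^{-1}z=x\,b^{-1}x^{-1}b\,z\in\cG[\gamma,\delta].
\]

\emph{General position.} By Lemma \ref{lem:gp}, choose $c\in\cG\gamma$ with $cR$ transverse to $R$. Let $I:=R\cap cR$, so that $\dim I\leq 2\eta$. Next choose $d\in\cG\delta$ with $d^{-1}R$ transverse to $R$ and disjoint from $I\cup c^{-1}I$. Conditions (a) and (b) of Proposition \ref{prop:prescribe} now hold.

By Lemma \ref{lem:gp} again, choose $b\in\cG\beta$ satisfying the open conditions
\begin{equation}\label{eqn:b}
b(x^{-1}I)\cap(R\cup\{o\})=\emptyset,\qquad o\notin b(R\cup zR).
\end{equation}
Condition (c) of Proposition \ref{prop:prescribe} reads $I\cap jR=\emptyset$. Equivalently, the compact set
\[
Z:=b(x^{-1}I)\times b(zR)\subseteq M^2
\]
misses the graph $Y:=\{(p,x(p)):p\in M\}$. By (\ref{eqn:b}), no point of $b(x^{-1}I)$ is fixed by $x$. So the part of $Z$ on the diagonal has a relatively open neighborhood in $Z$ whose closure misses $Y$. The rest of $Z$ is a compact set of pairs of distinct points, and
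\[
\dim Z+\dim Y-8\leq(2+3\eta)+4-8<0 .
\]
By Lemma \ref{lem:gp} with $m=2$, a small perturbation of $b$ achieves (c) and preserves (\ref{eqn:b}). This fixes $b$, $a$ and $j$.

\smallskip
\emph{The equation near $R$.} By Proposition \ref{prop:prescribe}, we may change $c$ and $d$ within their cosets so that $[c,d]\in G(R)\,j$. Let $o_1:=(bz)^{-1}(o)$. By (\ref{eqn:b}) we have $o_1\notin R$ and $b^{-1}(o)\notin R$. Hence $j(o_1)=xb^{-1}(o)\notin R$ as well. So Proposition \ref{prop:absorb} applies. It gives $c'\in\cG\gamma$, $d'\in\cG\delta$ and an open ball $T\ni o_1$ with
\[
[c',d']=y\,j\qquad\text{for some }y\in G(R).
\]

\smallskip
\emph{Removing the error $y$.} The element $y$ is supported in a compact set $K\subseteq M-R$. Let $y_n:=x^nyx^{-n}$, which is supported in $x^n(K)$. Since $bz(T)$ is a neighborhood of $o$, we can fix $n$ with $x^n(K)\subseteq bz(T)$. Then
\[
u:=(bz)^{-1}\,y_n\,(bz)
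\]
is supported in $T$. For each $k$ we have $y_{k+1}x=xy_k$, and so $y_kx=y_k(y_{k+1}x)y_k^{-1}$. Therefore
\[
yx=w\,(y_nx)\,w^{-1},\qquad\text{where } w:=y_0y_1\cdots y_{n-1}\in\cG .
\]
Define
\[
a':=b^{-1}(y_nx)\,b\in\cG\alpha,\qquad b':=wb\in\cG\beta .
\]
Then $b'a'b'^{-1}=yx$, so $[a',b']=a'x^{-1}y^{-1}$. Using $j=xb^{-1}x^{-1}bz$, we compute
\[
[a',b'][c',d']=a'x^{-1}j=b^{-1}y_n\,b\,z=z\,u .
\]
By Proposition \ref{prop:absorb}(b) there are $c''\in\cG\gamma$ and $d''\in\cG\delta$ with $[c'',d'']=[c',d']u^{-1}$. Thus $[a',b'][c'',d'']=z$.
\end{proof}

\section{Theorems \ref{thm:nielsen} and \ref{thm:flat}: Surface groups and flat bundles}\label{sec:consequences}

\begin{proof}[Proof of Theorems \ref{thm:nielsen} and \ref{thm:flat}]
Consider tuples $(\alpha_1,\beta_1,\dots,\alpha_g,\beta_g;e)$, where $\alpha_i,\beta_i\in\Diff^+(M)$ and $e$ is a path in $\Diff^+(M)$ from $\prod_i[\alpha_i,\beta_i]$ to $\Id$. Such a tuple defines an $M$-bundle over $\Sigma_g$: take the suspension of the $\alpha_i,\beta_i$ over the complement of a disk, and use $e$ to glue in a product bundle over the disk. Every bundle with structure group $\Diff^+(M)$ arises in this way. The isomorphism class of the bundle does not change when the tuple varies continuously, and the bundle is flat if $e$ is constant.

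Given a tuple, let $\mu:=\prod_{i\geq 3}[\alpha_i,\beta_i]$. Apply Theorem \ref{thm:lifting} to $\alpha_1,\beta_1,\alpha_2,\beta_2$ and the path $z_t:=e_t\mu^{-1}$. After a homotopy of $e$ relative to its endpoints, we have $e_t=[a_t,b_t][c_t,d_t]\mu$ for all $t$. The tuples
\[
(a_s,b_s,c_s,d_s,\alpha_3,\beta_3,\dots,\alpha_g,\beta_g;\ e|_{[s,1]}),\qquad s\in[0,1],
\]
join the given tuple to one whose path is constant. This proves Theorem \ref{thm:flat}.

For Theorem \ref{thm:nielsen}, let the $\alpha_i,\beta_i$ represent the images under $\rho$ of the standard generators. A path $e$ exists because $\rho$ is a homomorphism. The diffeomorphisms in the tuple at $s=1$ represent the same mapping classes and satisfy the defining relation of $\pi_1(\Sigma_g)$.
\end{proof}

To prove Corollary \ref{cor:rational} we must first lift from $\Gamma(M)$ to $\MCG(M)$. For K3 manifolds, Baraglia--Konno \cite[Theorem 1.1]{BK} proved that $\MCG(M)\to\Gamma(M)$ has a section. For rational manifolds the same fact follows from the classical Cremona action \cite{dolgachev-ortland}; we include the argument for completeness.

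\begin{lem}\label{lem:section}
For $N\geq 3$, the map $\MCG(M_N)\to\Gamma(M_N)$ has a section.
\end{lem}
\begin{proof}
Let $L,E_1,\dots,E_N$ be the standard basis of $H_2(M_N;\Z)$. Let $r_0,r_1,\dots,r_N$ be the reflections in the classes
\[
L-E_1-E_2-E_3,\quad E_1-E_2,\quad\dots,\quad E_{N-1}-E_N,\quad E_N .
\]
The group $\Gamma(M_N)$ is generated by $-\Id$ and these reflections (\cite{wall, FM}; see also \cite{li-li}). The listed classes are linearly independent, and distinct ones have intersection number $0$ or $1$. So $W:=\langle r_0,\dots,r_N\rangle$ is a Coxeter group in its geometric representation \cite[Chapter 5]{humphreys}. Its defining relations are $r_i^2=1$ and $(r_ir_k)^{m}=1$ for $i<k$. Here $m=2$ if the two classes are orthogonal, and otherwise $m=3$ if $k<N$ and $m=4$ if $k=N$. Since $W$ preserves each component of the positive cone, $\Gamma(M_N)=W\times\{\pm\Id\}$. We lift the generators and check the relations.

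The blowups $X_p$ of $\CP^2$ at ordered $N$-tuples $p$ of distinct points form a smooth bundle over a simply connected base. They are therefore identified with $M_N$ canonically up to isotopy, and any orientation-preserving diffeomorphism $X_p\to X_{p'}$ defines an element of $\MCG(M_N)$. For $1\leq i<N$, let $s_i$ be defined by exchanging the labels $i$ and $i+1$. Let $s_0$ be defined, for general $p$, by a quadratic Cremona transformation based at $p_1,p_2,p_3$. Let $\kappa$ be defined by complex conjugation. In each case the choices form a connected space, so the mapping class is well defined. These classes lift $r_0,\dots,r_{N-1}$ and $-\Id$.

Consider a word in $s_0,\dots,s_{N-1},\kappa$ that acts trivially on homology. It contains $\kappa$ an even number of times. For general $p$ it is thus represented by a biholomorphism $X_p\to X_{p'}$ preserving $L,E_1,\dots,E_N$. Such a map is induced by an element of the connected group $\PGL_3(\C)$, so its mapping class is trivial. This verifies all relations that do not involve $r_N$.

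A $(-1)$-curve $E\subseteq X_p$ has a tubular neighborhood diffeomorphic to the blowup of the unit ball of $\C^2$ at $0$. An identification that respects the orientations of the neighborhood and of $E$ is unique up to isotopy. Complex conjugation on $\C^2$ is the rotation by $\pi$ of the plane $\sqrt{-1}\,\R^2$. Let $t_E$ be the class of the diffeomorphism that rotates this plane by an angle depending on the radius, equal to $\pi$ near $E$ and to $0$ near the boundary (cf.\ \cite[Section 3.2]{lee}). It induces the reflection in $[E]$.

The square $t_E^2$ is the twist along the boundary $3$-sphere by the nontrivial loop in $\SO(4)$. This loop is homotopic to a loop in $\mathrm U(2)$, and $\mathrm U(2)$ acts on the blown-up ball, so $t_E^2=1$. The model commutes with complex conjugation. Hence a holomorphic or antiholomorphic isomorphism $X_p\to X_{p'}$ conjugates $t_E$ to the corresponding class for the image of $E$.

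Put $s_N:=t_{E_N}$. Then $s_N^2=1$, and $s_N$ commutes with $\kappa$. For $i<N$ we have $s_i^{-1}s_Ns_i=t_{E'}$, where $E'$ is the $(-1)$-curve in the class $r_i(E_N)$. If $r_i$ fixes $E_N$, then $s_i$ commutes with $s_N$. Otherwise $E'$ is disjoint from $E_N$, so $t_{E'}$ commutes with $s_N$ and $(s_is_N)^4=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rational}]
Compose the given homomorphism with the section of Lemma \ref{lem:section} or of \cite[Theorem 1.1]{BK}, and apply Theorem \ref{thm:nielsen}.
\end{proof}

\end{document}
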